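\documentclass[12pt, reqno]{amsart}

\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\eps{\varepsilon}
\def\d{{\,{\rm d}}}
\def\bN{\mathbb N}
\def\bR{\mathbb R}
\def\bT{\mathbb T}
\def\bZ{\mathbb Z}
\def\ba{\mathbf a}
\def\bx{\mathbf x}
\def\by{\mathbf y}
\def\blam{\boldsymbol\lambda}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\fJ{\mathfrak J}
\def\fM{\mathfrak M}
\def\fS{\mathfrak S}
\def\meas{\mathrm{meas}}

\begin{document}

\title{A Dirichlet theorem for diagonal forms}
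\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real diagonal form of degree $k$ and height one, with $Ck^2$ coefficients of each sign, is $O_k(X^{-k})$ at some non-zero integer point of $[0,X]^s$. The bound is sharp, as is the order of magnitude of the number of variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $k \ge 2$, and let
\[
F(\bx) = \lambda_1 x_1^k + \cdots + \lambda_s x_s^k
\]
be an indefinite real form of height $|\blam| = \max_i |\lambda_i|$. It has been known since the work of Davenport and Heilbronn \cite{DH1946} that, for large $s$, the inequality $|F(\bx)| < 1$ has a non-trivial integer solution. The problem of bounding the least solution, uniformly in the coefficients, was taken up by Birch and Davenport \cite{BD1958} for squares, by Pitman and Ridout \cite{PR1967} for cubes, and by Pitman \cite{Pit1971} in general. For recent work on squares, see \cite{BGH2022}.

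Suppose for the moment that the coefficients are integers. Following Birch \cite{Bir1970}, Schmidt \cite{Sch1979a} proved that if at least $c(k,\eps)$ of them are positive and at least $c(k,\eps)$ are negative, then $F$ has a non-trivial zero in non-negative integers with
\[
x_i \le |\blam|^{1/k + \eps}.
\]
The exponent $1/k$ cannot be lowered. Schlickewei \cite{Schl1979} obtained a counterpart for real coefficients; Baker's book \cite{Bak1986} gives an account of the subject. These results leave open whether the $\eps$ is needed, and how many variables it takes to reach the exponent $1/k$.

We answer both questions, for real as well as integer coefficients.

\begin{thm}
\label{MainThm}
There is an absolute constant $C$ such that the following holds. Suppose that at least $Ck^2$ of the real numbers $\lambda_i$ are positive and at least $Ck^2$ are negative. Then, for every $X \ge 1$, there is a non-zero $\bx \in \bZ^s \cap [0,X]^s$ with
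\[
|F(\bx)| \ll_k |\blam| X^{-k}.
\]
\end{thm}

The form $\sum_{i \le n} (x_i^k - \sqrt 2 \, y_i^k)$ shows that only the implied constant can be improved. Nor can $Ck^2$ be replaced by $k^2/2$ when $p = k+1$ is prime. Indeed, as in Davenport and Lewis \cite{DL1963}, the form
\[
\sum_{j=0}^{k-1} p^j \sum_{i=1}^k c_i x_{ij}^k
\]
has no non-trivial integer zero if every $c_i$ is $1$ modulo $p$, whatever the signs.

\begin{cor}
\label{MainCor}
\begin{enumerate}[(a)]
\item If the coefficients in Theorem \ref{MainThm} are integers, then $F$ has a non-trivial integer zero with $0 \le x_i \ll_k |\blam|^{1/k}$.
\item Let $s \ge 2 \lceil Ck^2 \rceil$. For any $\theta_1, \ldots, \theta_s \in \bR$ and $X \ge 1$, there is a non-zero $\bx \in \bZ^s \cap [0,X]^s$ with
\[
\| \theta_1 x_1^k + \cdots + \theta_s x_s^k \| \ll_k X^{-k}.
\]
\item Let $s \ge 2 \lceil Ck^2 \rceil$. For any $q \in \bN$ and $a_1, \ldots, a_s \in \bZ$, there are integers $0 \le x_i \ll_k q^{1/k}$, not all zero, such that $q$ divides $a_1 x_1^k + \cdots + a_s x_s^k$.
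\end{enumerate}
\end{cor}

For Part (a), take $X$ to be a large multiple of $|\blam|^{1/k}$. For Part (b), translate the $\theta_i$ by integers so that half lie in $[1,2)$ and the rest in $[-2,-1)$. Part (c) is the case $\theta_i = a_i/q$. Each of the three bounds is sharp up to the constant, though we expect that fewer variables suffice in (b) and (c). The problem in Part (b) goes back to Cook \cite{Coo1972}; see also \cite{Bak1986, Yeo2022}. The condition $x_i \ge 0$ is no restriction when $k$ is even. If $k$ is odd and it is dropped, then smaller zeros exist in sufficiently many variables \cite{Sch1979b}.

The quadratic number of variables is caused by primes that divide most of the coefficients. In their absence, a linear number will do.

\begin{thm}
\label{LinearThm}
There is an absolute constant $C$ such that the following holds. Let the $\lambda_i$ be non-zero integers, at least $Ck$ of each sign, and suppose that every prime is coprime to at least $Ck$ of them. Then $F$ has a zero in positive integers with $x_i \ll_{s,k} |\blam|^{1/k}$.
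\end{thm}

\subsection*{Methods}

We use the circle method. The coefficients are as large as $X^k$, whereas Weyl's inequality saves only a small power of $X$, so we cannot afford to lose a power of the height. Instead of appealing to Weyl's inequality on the minor arcs, we count the frequencies $\alpha$ at which all of the exponential sums are large at once. Our analytic input is the following mean value estimate of Chow and Dietmann \cite[Theorem 1.2]{CD2026}.

\begin{thm}[Chow--Dietmann]
\label{MeanValue}
For each $k$ there are a positive integer $t = O(k)$, a constant $d_k > 0$ and sets $\cA(Y) \subseteq [1,Y] \cap \bZ$ such that $\# \cA(Y) \sim d_k Y$ and
\[
\int_\bT \Bigl| \sum_{n \in \cA(Y)} e(\alpha n^k) \Bigr|^t \d \alpha \ll_k Y^{t-k+4/k^2}.
\]
The constant in $t = O(k)$ is absolute.
\end{thm}

For bounded $k$ this follows from Hua's lemma. The earlier estimates for smooth Weyl sums \cite{Woo1992} would serve our purpose at the cost of a factor $\log k$ in the number of variables.

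From Theorem \ref{MeanValue} we build a normalised Weyl sum of length $P$ which exceeds $1/W$ on only $W^{O(k)}$ arcs of length $P^{-k}$, with no loss in terms of $P$. Two of the variables confine $\alpha$ to the neighbourhood of an arithmetic progression. Each of the others restricts the position of $\alpha$ in this progression to a few residue classes, and Shearer's inequality combines these restrictions.

For integer coefficients, this succeeds provided that every prime is coprime to a large multiple of $k$ coefficients. We arrange this by a version of the Davenport--Lewis normalisation \cite{DL1963}, which treats all primes together and abandons a variable once it becomes too expensive. For real coefficients, we use a dichotomy in the spirit of Birch and Davenport \cite{BD1958}. Either the count succeeds and only the arc around zero matters, or many of the coefficients can be rescaled and rounded to integers.

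\subsection*{Notation}
We write $\bT = \bR/\bZ$ and $e(x) = e^{2 \pi i x}$, and $\|x\|$ is the distance from $x$ to the nearest integer. The letter $p$ denotes a prime. From now on, implied constants may depend on $k$. They never depend on the coefficients, nor on the parameters $\delta$, $Q$ and $\Lambda$ introduced below. Put
\[
S(q,a) = \sum_{x=1}^q e(ax^k/q), \qquad V(\xi) = \int_0^1 e(\xi y^k) \d y.
\]
We shall use the standard bounds \cite[Chapters 2 and 4]{Vau1997}
\begin{equation}
\label{standard}
S(q,a) \ll q \, (q/(q,a))^{-1/k}, \qquad V(\xi) \ll (1+|\xi|)^{-1/k}.
\end{equation}

\section{Setup}
\label{setup}

The variables will be weighted according to the following result, which we prove in \S \ref{weights}.

\begin{prop}
\label{Weight}
There are an integer $K$, with $k \le K \le C_0 k$ for an absolute constant $C_0$, and a number $\sigma = \sigma(k) > 0$, such that the following holds. For each large real $P$ there is a probability measure $\mu_P$ on $[1,P] \cap \bZ$ for which
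\[
f_P(\alpha) = \sum_n \mu_P(n) e(\alpha n^k)
\]
has these properties.
\begin{enumerate}[(a)]
\item For every $W \ge 1$, the set $\{ \alpha \in \bT: |f_P(\alpha)| \ge 1/W \}$ can be covered by $O(W^K)$ arcs of length $P^{-k}$.
\item If $1 \le W \le P^\sigma$ and $|f_P(\alpha)| \ge 1/W$, then $q + P^k \| q \alpha \| \ll W^k$ for some $q \in \bN$.
\item For fixed $Q$, uniformly in $q \le Q$, $a \in \bZ$ and $|\xi| \le Q$,
\[
f_P(a/q + \xi/P^k) = q^{-1} S(q,a) V(\xi) + o(1) \qquad (P \to \infty).
\]
\end{enumerate}
\end{prop}

Put
\[
r = 16K, \qquad T = 13rk.
\]
Let $A \ge B \ge 2$ be real. We say that $\blam = (\lambda_i)_{i \in \cS}$ has \emph{type} $(A,B,n)$ if $\cS$ is partitioned into sets $\cS_0, \cS_+, \cS_-$, each of size $n$, such that
\[
1 \le |\lambda_i| \le B \quad (i \in \cS_0), \qquad 1 \le \pm \lambda_i \le A \quad (i \in \cS_\pm).
\]
In this situation, we write
\[
h_i = B \quad (i \in \cS_0), \qquad h_i = |\lambda_i| \quad (i \in \cS_\pm),
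\]
so that $|\lambda_i| \le h_i \le A$. We will prove the following two statements, using the first to obtain the second.

\begin{prop}
\label{IntegerProp}
If an integer vector $\ba$ has type $(A,B,T)$, then there is a non-zero $\bx \in \bZ_{\ge 0}^\cS$ such that $\sum_i a_i x_i^k = 0$ and $h_i x_i^k \ll AB$ for all $i$.
\end{prop}

\begin{prop}
\label{RealProp}
If a real vector $\blam$ has type $(A,B,2T)$, then there is a non-zero $\bx \in \bZ_{\ge 0}^\cS$ such that $|\sum_i \lambda_i x_i^k| < 1$ and $h_i x_i^k \ll AB$ for all $i$.
\end{prop}

Three elementary lemmas are common to both proofs. The first is an arithmetic form of Shearer's inequality. For $\cT \subseteq \bZ$, let $\nu(\cT; d)$ be the number of residue classes modulo $d$ that meet $\cT$.

\begin{lem}
\label{Shearer}
Let $d_i$, for $i \in \cI$, be positive integers, and let $1 \le n \le \# \cI$. Define $E \in \bN$ by taking $v_p(E)$ to be the $n^{\mathrm{th}}$ largest of the $v_p(d_i)$, for each $p$. Then each prime divides fewer than $n$ of the numbers $d_i/(d_i,E)$, and for any $\cT \subseteq \bZ$ we have
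\[
\nu(\cT; E)^n \le \prod_{i \in \cI} \nu(\cT; d_i).
\]
\end{lem}

\begin{proof}
The first assertion is immediate. Encode a residue modulo $E$ by the base $p$ digits of its reduction modulo $p^{v_p(E)}$, for each $p \mid E$. Reduction modulo $(d_i,E)$ is then the projection onto a subset of the digits, and every digit belongs to at least $n$ of these subsets. Shearer's product theorem \cite{CGFS1986} states that, for such a family of projections, the $n^{\mathrm{th}}$ power of the size of a set is at most the product of the sizes of its images.
\end{proof}

In the next two lemmas, and throughout, $\cI$ is an index set of size $O(1)$. Given numbers $W_i \ge 1$ for $i \in \cI$, we write
\[
\Pi = \prod_{i \in \cI} W_i.
\]
We will often use the fact that fewer than $n$ indices can have $W_i > \Pi^{1/n}$.

\begin{lem}
\label{tail}
Let $\phi_i$, for $i \in \cI$, be $1$-bounded measurable functions on an interval, and let $\Psi$ be their product. Suppose that, for all choices of $W_i \ge 1$,
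\begin{equation}
\label{joint}
\meas \{ \alpha: |\phi_i(\alpha)| \ge 1/W_i \text{ for all } i \in \cI \} \ll \Pi^{1/2}/N.
\end{equation}
Then, for any $\delta > 0$,
\[
\int_{|\Psi| \le \delta} |\Psi(\alpha)| \d \alpha \ll \delta^{1/4}/N.
\]
\end{lem}

\begin{proof}
Let the $W_i$ run over powers of $2$. On the set where $1/W_i \le |\phi_i| < 2/W_i$ for all $i$, we have $1/\Pi \le |\Psi| \ll 1/\Pi$. The integral is therefore
\[
\ll N^{-1} \sum_{\Pi \ge 1/\delta} \Pi^{-1/2} \le N^{-1} \delta^{1/4} \sum \Pi^{-1/4} \ll \delta^{1/4}/N. \qedhere
\]
\end{proof}

\begin{lem}
\label{SingularIntegral}
Let $c_i \in [-1,1]$ for $i \in \cI$. Suppose that at least $k$ of the $c_i$ equal $1$, and at least $k$ equal $-1$. If $Q$ is large in terms of $k$, then
\[
\fJ(Q) := \int_{-Q}^Q \prod_{i \in \cI} V(c_i \xi) \d \xi \gg 1.
\]
\end{lem}

\begin{proof}
The integrand is $O((1+|\xi|)^{-2})$. Hence $\fJ(Q) = \fJ(\infty) + O(1/Q)$, and $\fJ(\infty)$ is the value at $0$ of the continuous density of $\sum c_i y_i^k$, where the $y_i$ are independent and uniform on $[0,1]$. Label the indices so that $c_1 = 1$ and $c_2 = -1$. With probability $\gg 1$, we have $y_2^k \in [1/3,2/3]$ and $\sum_{i \ge 3} y_i^k \le 1/4$. As the density of $y_1^k$ is at least $1/k$ throughout $(0,1)$, it follows that $\fJ(\infty) \gg 1$.
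\end{proof}

\section{Large values of a weighted Weyl sum}
\label{weights}

In this section we prove Proposition \ref{Weight}. We begin with a standard fact about unweighted sums.

\begin{lem}
\label{Weyl}
Let $Y$ be large, and let $1 \le W \le Y^{1/(2k^2)}$. If $|\sum_{n \le Y} e(\alpha n^k)| \ge Y/W$, then $q + Y^k \| q \alpha \| \ll W^k$ for some $q \in \bN$.
\end{lem}

\begin{proof}
Choose coprime $a$ and $q$ with $q \le Y^{k-1}$ and $|q\alpha - a| \le Y^{1-k}$. If $q > Y$ then $k \ge 3$, and the sum is $O_\eps(Y^{1 + \eps - 1/(k^2-k)})$ by \cite[Theorem 5]{Bou2017}. This contradicts the hypothesis, so $q \le Y$. By \cite[Theorem 4.1]{Vau1997}, the sum is now
\[
Y q^{-1} S(q,a) V(Y^k(\alpha - a/q)) + O(Y^{2/3}),
\]
and the result follows from \eqref{standard}.
\end{proof}

We now construct the measure. It is supported on products of a number free of small primes with a short unrestricted factor; Davidson \cite{Dav2026} uses weights of a similar shape. By the trivial bound, we may assume that $t$ is even in Theorem \ref{MeanValue}. Put
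\[
\gamma = k^{-3}, \qquad \eta = \gamma d_k/8, \qquad Y = P^{1-\gamma}, \qquad \rho = 1 - 1/\log P.
\]
Write each $n \le Y$ as $dm$, where $d$ is composed of primes up to $P^\eta$ and $m$ of larger primes. The sum of $\log d$ over $n \le Y$ is at most
\[
Y \sum_{p \le P^\eta} \frac{\log p}{p-1} \le 2 \eta Y \log P,
\]
so $d > P^\gamma$ for at most $d_k Y/4$ values of $n$. Hence $\gg Y$ elements of $\cA(Y)$ have $d \le P^\gamma$ and $m > P^{1-3\gamma}$. Sort these according to $d$ and to the interval $(\rho M, M]$ containing $m$, where $M = \rho^j Y/d$ for some integer $j \ge 0$. The sum of $M$ over all pairs $(d,j)$ is $O(Y \log^2 P)$. We thus find $d$, $M$ and a set $\cM \subseteq (\rho M, M]$ of integers with no prime factor up to $P^\eta$, such that
\[
d \cM \subseteq \cA(Y), \qquad \# \cM \gg M/\log^2 P, \qquad P^{1-3\gamma} \le M \le P^{1-\gamma}.
\]

Put $U = P/M \ge P^\gamma$. Let $\mu_P$ be the law of $mu$, where $m \in \cM$ and $u \in [1,U] \cap \bZ$ are independent and uniform. An integer up to $P$ has at most $2^{1/\eta}$ divisors in $\cM$, so
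\begin{equation}
\label{flat}
\mu_P(n) \ll P^{-1} \log^2 P.
\end{equation}
As $t$ is even, the integral in Theorem \ref{MeanValue} counts solutions to an equation, and does not increase when $\cA(Y)$ is replaced by $\cM$. Applying H\"older's inequality to the average over $u$, we obtain
\begin{equation}
\label{moment}
\int_\bT |f_P(\alpha)|^t \d \alpha \ll (Y/\#\cM)^t Y^{-k+4/k^2} \ll P^{3\gamma t + k\gamma - k + 4/k^2} \le P^{-k + C_1/k^2},
\end{equation}
where $C_1$ is an absolute constant.

Next, let $q \le P^\eta$, $a \in \bZ$ and $|\xi| \le P^\eta$. Every $m \in \cM$ is coprime to $q$, whence $S(q,am^k) = S(q,a)$. Splitting the sum over $u$ into residue classes and comparing with an integral incurs a relative error $O(q(1+|\xi|)/U)$, so
\begin{equation}
\label{approx}
f_P(a/q + \xi/P^k) = \frac{S(q,a)}{q \, \#\cM} \sum_{m \in \cM} V(\xi m^k/M^k) + O(P^{-\eta}).
\end{equation}

\begin{proof}[Proof of Proposition \ref{Weight}]
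Part (c) follows from \eqref{approx}, since $m/M \to 1$ uniformly for $m \in \cM$.

For Part (b), we use a familiar amplification, as in \cite[Lemma 4.5]{GT2012}. Let $\sigma < \eta$ be small in terms of $k$; the constants in $O(\sigma)$ below are independent of $\sigma$. For at least $\#\cM/(2W)$ elements $m \in \cM$, we have
\[
\Bigl| \sum_{u \le U} e(\alpha m^k u^k) \Bigr| \ge U/(4W).
\]
By Lemma \ref{Weyl} and the pigeonhole principle, there are $q_0 \le P^{O(\sigma)}$ and a set $\cM_1 \subseteq \cM$, of size at least $M P^{-O(\sigma)}$, such that
\begin{equation}
\label{recurrent}
\| q_0 \alpha m^k \| \le P^{O(\sigma)} U^{-k} \qquad (m \in \cM_1).
\end{equation}
The sequence $(q_0 \alpha m^k)_{m \le M}$ therefore has discrepancy at least $P^{-O(\sigma)}$. The Erd\H{o}s--Tur\'an inequality and Lemma \ref{Weyl} now supply a multiple $q_1 \le P^{O(\sigma)}$ of $q_0$, and an integer $a_1$, such that $\beta = q_1 \alpha - a_1$ satisfies $|\beta| \le P^{O(\sigma)} M^{-k}$.

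The integer nearest to $\beta m^k$ takes at most $P^{O(\sigma)}$ values for $m \le M$. It therefore agrees for two elements $m, m' \in \cM_1$ with $m - m' \ge M P^{-O(\sigma)}$. By \eqref{recurrent},
\[
|\beta| (m-m')^k \le |\beta| (m^k - m'^k) \le P^{O(\sigma)} U^{-k},
\]
so in fact $|\beta| \le P^{O(\sigma) - k}$. If $\sigma$ is small enough, then $\alpha = a/q + \xi/P^k$ with $(a,q) = 1$ and $q, |\xi| \le P^\eta$. Now \eqref{approx} and \eqref{standard} give $1/W \ll (q + q|\xi|)^{-1/k}$, as required.

For Part (a), let $\alpha_1, \ldots, \alpha_J \in \bT$ be $P^{-k}$-separated points with $|f_P(\alpha_j)| \ge 1/W$. It suffices to show that $J \ll W^K$. Note that the set of $\alpha$ for which $q + P^k \| q \alpha \| \le Z$ is soluble can be covered by $O(Z^2)$ arcs of length $P^{-k}$. Thus, if $W \le P^\sigma$ then Part (b) gives $J \ll W^{2k}$.

If $P^\sigma < W \le P^{1/(6k^2)}$, then we use the Hal\'asz--Montgomery argument, in the manner of Bourgain \cite{Bou1989}. For suitable unimodular $z_j$, Cauchy's inequality and \eqref{flat} give
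\[
\frac{J^2}{W^2} \le \sum_n \mu_P(n) \Bigl| \sum_{j \le J} z_j e(\alpha_j n^k) \Bigr|^2 \ll \frac{\log^2 P}{P} \sum_{i,j \le J} \Bigl| \sum_{n \le P} e((\alpha_i - \alpha_j) n^k) \Bigr|.
\]
The pairs for which the inner sum is smaller than $P/W^3$ make a negligible contribution. By Lemma \ref{Weyl}, there are $O(J W^{6k})$ other pairs. Hence $J \ll W^{6k+3}$.

Finally, suppose that $W > P^{1/(6k^2)}$. The large sieve inequality, applied to $f_P^{t/2}$, combines with \eqref{moment} to give
\[
J W^{-t} \ll P^k \int_\bT |f_P(\alpha)|^t \d \alpha \ll W^{6C_1}.
\]
We may therefore take $K = \lceil \max \{ 6k+3, t + 6C_1 \} \rceil$.
\end{proof}

\section{Normalisation}
\label{normalisation}

We now turn to Proposition \ref{IntegerProp}. We shall put $x_i = m_i y_i$ for $i \in \cI$, set the other variables to zero, and divide the equation by a common factor $g$. The substitution shortens the range of $y_i$. For the indices in a subset $\cG$, this loss is fully repaid by the division.

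\begin{lem}
\label{normal}
Let $\ba$ be an integer vector of type $(A,B,T)$. There exist sets $\cG \subseteq \cI \subseteq \cS$, and positive integers $g$ and $m_i$ $(i \in \cI)$, such that if
\[
b_i = \frac{a_i m_i^k}{g}, \qquad \ell_i = \frac{AB}{h_i m_i^k} \qquad (i \in \cI),
\]
then the $b_i$ are integers and the following hold.
\begin{enumerate}[(a)]
\item The set $\cG$ contains at least $r$ elements of each of $\cS_0, \cS_+, \cS_-$.
\item Every prime is coprime to $b_i$ for at least $r$ indices $i \in \cI$.
\item If $j \in \cG \cap \cS_0$ and $i \in \cG$, then $|b_j| \le \ell_i$ and $|b_i| \le \ell_j$.
\item Let $j \in \cG \cap \cS_0$, and let $D$ be a positive divisor of $b_j$. Suppose that each prime divides $D/(D,b_i)$ for fewer than $r/4$ indices $i \in \cG$. Then $D \le \ell_i$ for all $i \in \cI$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m_i(g)$ be the least $m \in \bN$ such that $g \mid a_i m^k$, and put $\tau = (\log B)/(4k)$. Choose $g$, among the positive integers up to $B^2$, so as to maximise
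\[
\Phi(g) = r \log g - \sum_{i \in \cS} \min \{ \log m_i(g), \tau \}.
\]
Write $m_i = m_i(g)$, and define
\[
\cI = \{ i \in \cS: m_i^{4k} < B \}, \qquad \cG = \{ i \in \cI: m_i^{2k} \le g \}.
\]
As $\Phi(g) \ge \Phi(1) = 0$, the sum over $i$ in $\Phi(g)$ is at most $r \log g \le 2r \log B$. Each index outside $\cI$ contributes $\tau$ to it, and each index in $\cI \setminus \cG$ contributes more than $(\log g)/(2k)$. Hence
\begin{equation}
\label{discards}
\# (\cS \setminus \cI) \le 8rk, \qquad \# (\cI \setminus \cG) \le 2rk,
\end{equation}
and Part (a) follows.

In Part (c) we have $m_i^k m_j^k \le g$, so
\[
|b_j| \le B m_j^k/g \le B/m_i^k \le \ell_i, \qquad |b_i| \le A m_i^k/g \le A/m_j^k = \ell_j.
\]

Now let $j \in \cI \cap \cS_0$ and $D \mid b_j$. Then $gD \le |a_j| m_j^k \le B^2$, so $\Phi(gD) \le \Phi(g)$. For $i \in \cI$ we have $m_i(gD) \le m_i D/(D,b_i)$, and the terms of the sum with $i \notin \cI$ cannot increase. Consequently,
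\begin{equation}
\label{extremal}
r \log D \le \sum_{i \in \cI} \min \Bigl\{ \log \frac{D}{(D,b_i)}, \tau \Bigr\}.
\end{equation}
If $p \mid b_j$ for some $j \in \cI \cap \cS_0$, then the case $D = p$ shows that $p \nmid b_i$ for at least $r$ indices $i \in \cI$. Otherwise the same holds by Part (a). This proves Part (b).

In Part (d), the product of the $D/(D,b_i)$ over $i \in \cG$ divides $D^{r/4}$. By \eqref{discards} and \eqref{extremal},
\[
r \log D \le \frac r4 \log D + 2rk \tau = \frac r4 \log D + \frac r2 \log B.
\]
Thus $D \le B^{2/3}$, whereas $\ell_i \ge B/m_i^k \ge B^{3/4}$ for all $i \in \cI$.
\end{proof}

\section{Simultaneous large values}
\label{simultaneous}

We retain the notation of Lemma \ref{normal}. Let $\Lambda$ be large in terms of $k$, and put
\[
N = \Lambda AB/g, \qquad L_i = \Lambda \ell_i, \qquad P_i = L_i^{1/k}, \qquad \Psi(\alpha) = \prod_{i \in \cI} f_{P_i}(b_i \alpha).
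\]
The case $D = 1$ of Part (d) shows that $L_i \ge \Lambda$. Observe also that
\begin{equation}
\label{ci}
c_i := b_i L_i/N = a_i/h_i \in [-1,1], \qquad c_i = \pm 1 \quad (i \in \cI \cap \cS_\pm).
\end{equation}
References to Parts (a)--(d) in this section are to Lemma \ref{normal}.

\begin{lem}
\label{pair}
Let $j \in \cG \cap \cS_0$, $l \in \cG \cap \cS_+$ and $0 < R < \Lambda/2$. If $\| b_j \beta \| \le R/L_j$ and $\| b_l \beta \| \le R/L_l$, then $|\beta - u/b_j| \le R/N$ for some $u \in \bZ$.
\end{lem}

\begin{proof}
Let $u$ and $v$ be the integers nearest to $b_j \beta$ and $b_l \beta$. By Part (c),
\[
|u b_l - v b_j| \le R|b_l|/L_j + R|b_j|/L_l \le 2R/\Lambda < 1.
\]
Hence $u/b_j = v/b_l$, and $|\beta - v/b_l| \le R/(b_l L_l) = R/N$.
\end{proof}

\begin{prop}
\label{IntegerJoint}
The functions $\phi_i(\alpha) = f_{P_i}(b_i \alpha)$ satisfy \eqref{joint} on $[0,1]$.
\end{prop}

\begin{proof}
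Let $\cE$ be the set in \eqref{joint}. By Part (a), there are $j \in \cG \cap \cS_0$ and $l \in \cG \cap \cS_+$ with $W_j, W_l \le \Pi^{1/r}$. Using Proposition \ref{Weight}(a), partition $\cE$ into $O(\Pi^{2K/r})$ classes, on each of which $b_j \alpha$ and $b_l \alpha$ are confined to arcs of lengths $1/L_j$ and $1/L_l$. Fix a class and an element $\alpha_0$ of it, and write $b = |b_j|$. By Lemma \ref{pair}, each $\alpha$ in the class satisfies
\[
|\alpha - \alpha_0 - u/b| \le 1/N
\]
for some integer $u$. Let $\cT$ be the set of $u$ that arise. The class has measure $O(\nu(\cT;b)/N)$.

As $|b_i|/N \le 1/L_i$, Proposition \ref{Weight}(a) shows for each $i \in \cI$ that
\begin{equation}
\label{arcs}
\{ b_i u/b: u \in \cT \} \text{ is covered modulo $1$ by $O(W_i^K)$ arcs of length $1/L_i$.}
\end{equation}
Put $d_i = b/(b,b_i)$. If $i \in \cG$ then $b < L_i$ by Part (c), so each arc contains at most one multiple of $1/b$. Therefore $\nu(\cT; d_i) \ll W_i^K$. Applying Lemma \ref{Shearer} to the indices in $\cG$, with $n = r/4$, we obtain a divisor $E$ of $b$ such that
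\[
\nu(\cT; E) \ll \Pi^{4K/r}.
\]
Put $D = b/E$. Then
\[
v_p(b_i) < v_p(D) \iff v_p(d_i) > v_p(E),
\]
which for any given $p$ holds for fewer than $r/4$ indices $i \in \cG$. By Part (d), we have $D < L_i$ for all $i \in \cI$.

Fix a residue class $u_0$ modulo $E$, and let $\cT' = \{ v \in \bZ: u_0 + Ev \in \cT \}$. Since $b_i (u_0 + Ev)/b = b_i u_0/b + b_i v/D$, we infer from \eqref{arcs} that
\[
\nu(\cT'; D/(D,b_i)) \ll W_i^K \qquad (i \in \cI).
\]
We apply Lemma \ref{Shearer} again, now to all of $\cI$ and with $n = r$. By Part (b), the modulus it produces is $D$ itself, so $\nu(\cT'; D) \ll \Pi^{K/r}$. Altogether,
\[
\meas(\cE) \ll \Pi^{7K/r}/N \le \Pi^{1/2}/N. \qedhere
\]
\end{proof}

Define major arcs
\[
\fM(Q) = \bigcup_{\substack{1 \le a \le q \le Q \\ (a,q) = 1}} \{ \alpha \in \bT: \| \alpha - a/q \| \le Q/N \}.
\]

\begin{lem}
\label{peaks}
For each $\delta \in (0,1)$ there exists $R = R(k,\delta)$ such that, if $\Lambda$ is large in terms of $k$ and $\delta$, then $|\Psi| \le \delta$ outside $\fM(R)$.
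\end{lem}

\begin{proof}
Suppose that $|\Psi(\alpha)| > \delta$. Apply Proposition \ref{Weight}(b) to each factor, with $W = 1/\delta$, and multiply the resulting denominators. For a suitable $R = R(k,\delta)$, we find a positive integer $q \le R$ such that
\begin{equation}
\label{common}
\| q b_i \alpha \| \le R/L_i \qquad (i \in \cI).
\end{equation}
Take any $j \in \cG \cap \cS_0$. Lemma \ref{pair} gives $|q \alpha - u/D| \le R/N$ for some reduced fraction $u/D$ with $D \mid b_j$. Hence $\| b_i u/D \| \le 2R/L_i < 1/\ell_i$, so $D \mid b_i$ whenever $D \le \ell_i$. By Part (c), this applies to all $i \in \cG$. By Part (d), it then applies to all $i \in \cI$. Part (b) now forces $D = 1$, and so $\| q \alpha \| \le R/N$.
\end{proof}

\section{The circle method}
\label{circle}

In this section, we prove Proposition \ref{IntegerProp} and Theorem \ref{LinearThm}. Let
\[
\mathfrak A(q) = \sum_{\substack{1 \le a \le q \\ (a,q)=1}} \prod_{i \in \cI} q^{-1} S(q, a b_i), \qquad \fS(Q) = \sum_{q \le Q} \mathfrak A(q).
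\]

\begin{lem}
\label{SingularSeries}
If $Q$ is large in terms of $k$, then $\fS(Q) \gg 1$.
\end{lem}

\begin{proof}
By Lemma \ref{normal}(b), the product of the $q/(q,b_i)$ is at least $q^r$. Thus \eqref{standard} gives $\mathfrak A(q) \ll q^{1-r/k} \le q^{-2}$. As in \cite[Chapter 2]{Vau1997}, it follows that
\[
\fS(Q) = \prod_p \chi_p + O(1/Q), \qquad \chi_p = 1 + O(p^{-2}),
\]
where $\chi_p$ is the $p$-adic density of solutions to $\sum_{i \in \cI} b_i y_i^k = 0$. It remains to bound $\chi_p$ from below in terms of $p$ and $k$. Put $w = v_p(k) + 1$ if $p$ is odd, and $w = v_2(k) + 2$ if $p = 2$. A unit that is a $k^{\mathrm{th}}$ power modulo $p^w$ is a $k^{\mathrm{th}}$ power in $\bZ_p$. Therefore $\chi_p \ge p^{-w \# \cI}$, provided that there is a solution modulo $p^w$ with $p \nmid b_i y_i$ for some $i$.

We find one by the classical argument. Let $H$ be the group of $k^{\mathrm{th}}$ powers of units modulo $p^w$. It has at most $4k$ orbits on $\bZ/p^w\bZ$. This is clear if $p = 2$. If $p$ is odd, then $H$ has order $(p-1)/(k,p-1)$ and acts freely on the non-zero residues, so there are at most $2k+1$ orbits. Label the coefficients so that $b_1, \ldots, b_{4k}$ are coprime to $p$, and put
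\[
\Sigma_0 = \{ 0 \}, \qquad \Sigma_n = \Sigma_{n-1} + b_n (H \cup \{0\}) \qquad (1 \le n \le 4k).
\]
These are increasing unions of orbits, so $\Sigma_n = \Sigma_{n-1}$ for some $n$. Then $\Sigma_{n-1}$ is invariant under adding $b_n$, and hence contains $-b_n$. This gives a solution with $y_n = 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{IntegerProp}]
Let $\delta > 0$ be small in terms of $k$. Let $Q \ge R(k,\delta)$ be large enough for Lemmas \ref{SingularIntegral} and \ref{SingularSeries} to apply, and then let $\Lambda$ be large. Proposition \ref{IntegerJoint}, together with Lemmas \ref{tail} and \ref{peaks}, gives
\[
\int_{\bT \setminus \fM(Q)} |\Psi(\alpha)| \d \alpha \ll \delta^{1/4}/N.
\]
The arcs in $\fM(Q)$ are disjoint, since $N \ge \Lambda$. On them, Proposition \ref{Weight}(c) and \eqref{ci} give
\[
\Psi(a/q + \xi/N) = \prod_{i \in \cI} q^{-1} S(q, ab_i) V(c_i \xi) + o(1) \qquad (\Lambda \to \infty),
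\]
uniformly in the coefficients. Therefore
\[
N \int_\bT \Psi(\alpha) \d \alpha = \fS(Q) \fJ(Q) + O(\delta^{1/4}) + o(1).
\]
This is positive for a choice of $\delta$, $Q$ and $\Lambda$ depending only on $k$. By orthogonality, there are positive integers $y_i$ with $y_i^k \le L_i$ and $\sum_{i \in \cI} b_i y_i^k = 0$. Put $x_i = m_i y_i$ for $i \in \cI$, and $x_i = 0$ otherwise. Then $\sum_i a_i x_i^k = 0$ and $h_i x_i^k \le \Lambda AB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LinearThm}]
Take $C$ so large that $Ck \ge 2r$. Let $\cS_0$ index $r$ coefficients of least absolute value, and divide the other indices into $\cS_\pm$ according to sign. Put $A = 2|\blam|$ and $B = 2 \max_{i \in \cS_0} |\lambda_i|$, and define $h_i$ as before. The conclusions of Lemma \ref{normal} hold with $\ba = \blam$, $g = m_i = 1$ and $\cG = \cI = \cS$; the hypothesis of Part (d) forces $D = 1$. Nothing else about the coefficients was used in \S\S \ref{simultaneous}--\ref{circle}. Allowing the constants to depend on $s$, we obtain a zero in positive integers with $h_i x_i^k \ll_{s,k} AB$. Finally, $h_i \ge B/2$ for all $i$.
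\end{proof}

\section{Real coefficients}
\label{real}

In this section, we prove Proposition \ref{RealProp} and deduce Theorem \ref{MainThm}. Let $\blam$ have type $(A,B,2T)$, and let $\Lambda$ be large in terms of $k$. We now put
\[
N = \Lambda AB, \qquad L_i = N/h_i, \qquad P_i = L_i^{1/k}, \qquad \Psi(\alpha) = \prod_{i \in \cS} f_{P_i}(\lambda_i \alpha).
\]
Note that
\begin{equation}
\label{lengths}
L_i \ge \Lambda B, \qquad \Lambda A \le |\lambda_i| L_i \le N \qquad (i \in \cS).
\end{equation}
Moreover, $L_i = \Lambda A$ for $i \in \cS_0$, and $|\lambda_i| L_i = N$ for $i \in \cS_\pm$. We assume, for a contradiction, that
\begin{equation}
\label{nosolution}
|F(\bx)| \ge 1 \quad \text{for every non-zero } \bx \in \bZ_{\ge 0}^\cS \text{ with } x_i^k \le L_i \quad (i \in \cS).
\end{equation}
The integer case shows that the coefficients are then far from being commensurable.

\begin{lem}
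\label{rounding}
Let $\beta, \eps > 0$ and $M \ge 1$ satisfy
\[
\beta > \eps/N, \qquad M^2 \max \{ \beta, \eps \} \le \Lambda^{1/2}.
\]
Then one of the sets $\cS_0, \cS_+, \cS_-$ contains fewer than $T$ indices $i$ for which there exists $m_i \in \bN$ with
\[
m_i^k \le M, \qquad \| m_i^k \lambda_i \beta \| \le \eps/L_i.
\]
\end{lem}

\begin{proof}
Suppose not. Keep $T$ such indices from each set, and put the other variables equal to zero. Let $a_i$ be the integer nearest to $m_i^k \lambda_i \beta$. For $l \in \cS_+$ we have $\lambda_l \beta > \eps/L_l$, so $a_l \ne 0$, and hence $MA\beta \ge 1/2$. By \eqref{lengths}, for every $i$,
\[
\frac{\eps}{L_i} \le \frac{\eps |\lambda_i|}{\Lambda A} \le \frac{2 \eps M}{\Lambda} |\lambda_i| \beta \le \frac{|\lambda_i| \beta}{2}.
\]
Thus $a_i/(m_i^k \lambda_i \beta) \in [1/2,3/2]$. It follows that $\ba$ has type $(3M\beta A, 3M\beta B, T)$, and that the associated numbers $h_i'$ satisfy $h_i' \ge m_i^k \beta h_i/2$.

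Proposition \ref{IntegerProp} furnishes a non-zero $\by$, with non-negative integer entries, such that $\sum a_i y_i^k = 0$ and $h_i' y_i^k \ll M^2 \beta^2 AB$. Putting $x_i = m_i y_i$, we have
\[
x_i^k/L_i = h_i x_i^k/N \ll M^2 \beta/\Lambda \le \Lambda^{-1/2}
\]
and
\[
|F(\bx)| = \frac1\beta \Bigl| \sum_i (m_i^k \lambda_i \beta - a_i) y_i^k \Bigr| \le \frac{\eps}{\beta} \sum_i \frac{x_i^k}{L_i} \ll M^2 \eps/\Lambda \le \Lambda^{-1/2}.
\]
As $\Lambda$ is large, this contradicts \eqref{nosolution}.
\end{proof}

\begin{prop}
\label{RealJoint}
The functions $\phi_i(\alpha) = f_{P_i}(\lambda_i \alpha)$, for $i \in \cS$, satisfy \eqref{joint} on $[-1,1]$.
\end{prop}

\begin{proof}
Let $\cE$ be the set in \eqref{joint}, where now $\Pi = \prod_{i \in \cS} W_i$. Choose $j \in \cS_0$ and $l \in \cS_+$ with $W_j, W_l \le \Pi^{1/r}$. As before, partition $\cE$ into $O(\Pi^{2K/r})$ classes, on each of which $\lambda_j \alpha$ and $\lambda_l \alpha$ are confined modulo $1$ to arcs of lengths $1/L_j$ and $1/L_l$. It suffices to show that each class has measure $O(\Pi^{3K/r}/N)$.

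Fix a class and an element $\alpha_0$ of it. For $\alpha$ in the class, let $u$ and $v$ be the integers nearest to $\lambda_j (\alpha - \alpha_0)$ and $\lambda_l (\alpha - \alpha_0)$. Then
\[
|u| \le 3|\lambda_j|, \qquad |u \lambda_l - v \lambda_j| \le 2/\Lambda, \qquad |\alpha - \alpha_0 - v/\lambda_l| \le 1/N.
\]
Any two such vectors $(u,v)$ have determinant at most $12/\Lambda$ in absolute value, and so are parallel. If they all vanish, then the class has measure at most $2/N$. Otherwise they are integer multiples of a primitive vector $(u_0,v_0)$, with $|u_0 \lambda_l - v_0 \lambda_j| \le 2/\Lambda$. As $|\lambda_j|, \lambda_l \ge 1$, neither coordinate vanishes, and we may take $v_0 > 0$. Then $v_0 B \ge \lambda_l/2$, which is to say that
\[
\omega := v_0/\lambda_l \ge 1/(2B).
\]
Each $\alpha$ in the class lies within $1/N$ of $\alpha_0 + n \omega$ for some integer $n$ with $|n| \le 3/\omega$. Let $\cT$ be the set of $n$ that arise. Our task is to prove that
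\begin{equation}
\label{task}
\# \cT \ll \Pi^{3K/r}.
\end{equation}

Put $\theta_i = \lambda_i \omega$, and let
\[
\cK_i = \{ n \in \bN: n \le 6/\omega, \ \| n \theta_i \| \le 1/L_i \}.
\]
By Proposition \ref{Weight}(a) and \eqref{lengths}, the points $n \theta_i$ with $n \in \cT$ lie in $O(W_i^K)$ arcs of length $1/L_i$. Thus $\cT$ is a union of $O(W_i^K)$ sets, in each of which all positive differences belong to $\cK_i$.

Let $J_i = \max \cK_i$, with $J_i = 0$ if $\cK_i$ is empty. If $n, n' \in \cK_i$, and $w, w'$ are the integers nearest to $n \theta_i, n' \theta_i$, then
\[
|nw' - n'w| \le 12/(\omega L_i) \le 24/\Lambda < 1.
\]
So when $J_i > 0$, the fraction $w/n$ is independent of $n \in \cK_i$, and lies within $1/(J_i L_i)$ of $\theta_i$. Let $d_i$ be its denominator in lowest terms. Then $\cK_i \subseteq d_i \bZ$, and
\begin{equation}
\label{di}
\nu(\cT; d_i) \ll W_i^K, \qquad \| n \theta_i \| \le \frac{n}{J_i L_i} \quad (n \in d_i \bN).
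\end{equation}

Set aside $r$ indices for which $J_i$ is least, let $J$ be the largest $J_i$ among them, and let $\cI$ be the set of the remaining indices. One of the indices set aside has $W_i \le \Pi^{1/r}$, so $\cT$ is covered by $O(\Pi^{K/r})$ intervals of length $J$. If $J = 0$ then \eqref{task} follows, so suppose that $J \ge 1$. Lemma \ref{Shearer}, with $n = r$, now gives $E$ such that $\nu(\cT; E) \ll \Pi^{K/r}$, and such that each prime divides fewer than $r$ of the numbers
\[
m_i = d_i/(d_i,E) \qquad (i \in \cI).
\]
Put $Z = J/E$. The part of $\cT$ in one of our intervals and one residue class modulo $E$ has the form $n_0 + E \cT'$, where
\[
\cT' \subseteq [0,Z] \cap \bZ, \qquad \nu(\cT'; m_i) \ll W_i^K \quad (i \in \cI).
\]
To obtain \eqref{task}, it remains to show that $\# \cT' \ll \Pi^{K/r}$. We may suppose that $Z > 1$.

We apply Lemma \ref{rounding} with
\[
\beta = E\omega, \qquad M = Z^{1/3}, \qquad \eps = Z^{-2/3}.
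\]
Its hypotheses hold, since $1/(2B) \le \beta \le 6/Z$. If $i \in \cI$ and $m_i^k \le M$, then $d_i \mid m_i^k E$, and \eqref{di} gives
\[
\| m_i^k \lambda_i \beta \| = \| m_i^k E \theta_i \| \le \frac{ME}{J L_i} = \frac{\eps}{L_i}.
\]
Each of $\cS_0, \cS_+, \cS_-$ has at least $2T - r$ elements in $\cI$. The lemma therefore shows that $m_i > Z^{1/(3k)}$ for more than $T - r > 12rk$ indices $i \in \cI$. More than $6rk$ of these also have $W_i \le \Pi^{1/(6rk)}$; call them \emph{useful}.

If $D \le Z$ is a positive integer, then $\prod_{i \in \cI} (m_i, D) \le D^r \le Z^r$. Hence $(m_i,D) > Z^{1/(6k)}$ for at most $6rk$ indices, and some useful index $i$ has
\[
\mathrm{lcm}(D, m_i) > D Z^{1/(6k)}.
\]
Starting from $D = 1$ and repeating, we find at most $6k$ useful indices for which the least common multiple of the $m_i$ exceeds $Z$. An element of $\cT'$ is determined by its residues to these moduli, whence
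\[
\# \cT' \ll (\Pi^{K/(6rk)})^{6k} = \Pi^{K/r}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{RealProp}]
We use the Beurling--Selberg minorant
\[
\psi(y) = \frac{1}{1-y^2} \Bigl( \frac{\sin \pi y}{\pi y} \Bigr)^2 = \int_{-1}^1 \hat \psi(\alpha) e(\alpha y) \d \alpha, \qquad \hat \psi(\alpha) = 1 - |\alpha| + \frac{\sin 2 \pi |\alpha|}{2 \pi}.
\]
As $\psi(y) \le 0$ for $|y| \ge 1$, the assumption \eqref{nosolution} implies that
\begin{equation}
\label{negative}
\int_{-1}^1 \hat \psi(\alpha) \Psi(\alpha) \d \alpha \le 0.
\end{equation}

Let $\delta > 0$ be small, and let $\Lambda$ be large in terms of $k$ and $\delta$. Suppose that $|\alpha| \le 1$ and $|\Psi(\alpha)| > \delta$. Just as for \eqref{common}, there is a positive integer $q \le R = R(k,\delta)$ such that $\| q \lambda_i \alpha \| \le R/L_i$ for all $i \in \cS$. We must have $|\alpha| \le R/N$, for otherwise Lemma \ref{rounding} would fail with $\beta = q|\alpha|$, $\eps = R$ and $M = 1$.

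Fix a large $Q \ge R$. For $|\alpha| > Q/N$ we use Proposition \ref{RealJoint} and Lemma \ref{tail}, and for $|\alpha| \le Q/N$ we use Proposition \ref{Weight}(c). With $c_i = \lambda_i/h_i$, this gives
\[
N \int_{-1}^1 \hat \psi(\alpha) \Psi(\alpha) \d \alpha = \fJ(Q) + O(\delta^{1/4}) + o(1) \qquad (\Lambda \to \infty),
\]
uniformly in the coefficients. By Lemma \ref{SingularIntegral}, the right side is positive for a choice of $\delta$, $Q$ and $\Lambda$ depending only on $k$. This contradicts \eqref{negative}. Hence \eqref{nosolution} is false, and there is a solution with $h_i x_i^k \le \Lambda AB$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}]
Take $C$ so large that $Ck^2 \ge 4T$ for all $k$, and let $\Lambda = \Lambda(k)$ be as in the last proof. The assertion is unchanged if $F$ is multiplied by a positive constant, so we may assume that $|\blam| = X^k/(4\Lambda)$. It then suffices to solve $|F(\bx)| < 1$. If some $|\lambda_i|$ is less than $1$, then a standard basis vector does so.

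Otherwise, select $4T$ coefficients of each sign, and let $\cS_0$ index $2T$ of these of least absolute value. From the rest of the selection, choose $2T$ of each sign to form $\cS_\pm$, and set all other variables to zero. The resulting vector has type $(A,B,2T)$, where $A = 2|\blam|$ and $B = 2 \max_{i \in \cS_0} |\lambda_i|$. As $h_i \ge B/2$ for all $i$, Proposition \ref{RealProp} delivers a non-zero solution with $0 \le x_i^k \le 2 \Lambda A = X^k$.
\end{proof}

\end{document}
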